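\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\dem}{dem}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{A nearly optimal algorithm for Steiner Tree and concave-cost flows\\ on planar and minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Steiner Tree} with $k$ terminals is the best-known exception to the square root phenomenon. Unlike \textsc{Subset TSP}, it is not believed to have a $2^{o(k)}n^{\Oh(1)}$-time algorithm on planar graphs, and for $n\geq 2^{\sqrt k}$ the known planar algorithms are no faster than the general ones. We show that the problem does obey a square root law, in which the root is taken of $k\log n$. On planar graphs, and more generally on weighted directed graphs excluding a fixed minor, it can be solved in time $2^{\Oh(k\log r/r)}n^{\Oh(r)}$ for every $r\geq 2$, and hence in time $2^{\Oh(\sqrt{k\log k\log n})}n^{\Oh(1)}$. The running time is subexponential in $k$ whenever the size of the input is. A reduction from \textsc{Clique} shows that the trade-off is conditionally optimal up to the factor $\log r$. The algorithm handles all uncapacitated concave-cost flow problems with polynomially bounded demands. It also solves the Euclidean Steiner tree problem for $k$ points in the plane with polynomially bounded integer coordinates exactly, in time $2^{\Oh(\sqrt k\log k)}$ on a real RAM.
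\end{abstract}

\section{Introduction}\label{sec:intro}

Since the work of Lipton and Tarjan~\cite{LT80}, separators have been used to solve hard problems on planar graphs in time exponential in $\sqrt n$. The same gain, known as the square root phenomenon, often appears for a parameter $k$ much smaller than $n$. When $k$ is the size of the solution, there are general methods for obtaining it, such as bidimensionality~\cite{DFHT05} and pattern covering~\cite{FLMPPS22,MPP26}, and they reach graphs excluding a fixed minor.

Less is known when $k$ counts the terminals of a network design problem, because the solution may then be arbitrarily large. Klein and Marx~\cite{KM14} solved \textsc{Subset TSP} on undirected planar graphs with small weights in time $2^{\Oh(\sqrt k\log k)}n^{\Oh(1)}$. Marx, Pilipczuk, and Pilipczuk~\cite{MPP22} obtained the same bound for directed planar graphs with arbitrary weights. They also proved that, under the Exponential-Time Hypothesis (ETH), planar \textsc{Steiner Tree} has no $2^{o(k)}n^{\Oh(1)}$-time algorithm~\cite{MPP18}. In~\cite{MPP22} they point to the lack of a general explanation of the phenomenon, and they read the contrast between these two problems as a sign that its limits are irregular.

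How much, then, does planarity help for \textsc{Steiner Tree}? In general graphs the problem can be solved in time $3^kn^{\Oh(1)}$~\cite{DW71}, in time $(2+\varepsilon)^kn^{\Oh_\varepsilon(1)}$~\cite{FKMRRW07}, and for small integer weights in time $2^kn^{\Oh(1)}$~\cite{BHKK07}. In undirected planar graphs with integer weights at most $W$, it can be solved in time $n^{\Oh(\sqrt k)}W$~\cite{MPP18}. The best exponent offered by these algorithms is of order $\min(k,\sqrt k\log n)$, so planarity brings nothing once $n\geq 2^{\sqrt k}$. The lower bound also needs a new basis, as ETH has recently been refuted; see~\cite{ELSX26} for an account.

\paragraph*{Our contribution.} We show that the right exponent is $\sqrt{k\log n}$, up to a factor $\sqrt{\log k}$ and assuming that \textsc{Clique} is as hard as it appears. The algorithm is new already for unweighted undirected planar graphs, but we give it for a much broader problem and for every class that excludes a minor.

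An instance of \textsc{Concave-Cost Flow}~\cite{EMV87} consists of a directed graph $G$, a demand vector $d\in\mathbb Z^{V(G)}$, and for each arc $e$ a nondecreasing concave function $\omega_e\colon\mathbb Z_{\geq0}\to\mathbb R_{\geq0}$ with $\omega_e(0)=0$. We seek $f\colon E(G)\to\mathbb Z_{\geq0}$ that minimizes $\sum_e\omega_e(f(e))$, subject to inflow minus outflow being $d(v)$ at every vertex $v$. The \emph{terminals} are the vertices with nonzero demand, and we write $D=\sum_v|d(v)|$. \textsc{Directed Steiner Tree} is the case where the root supplies one unit to each of the other terminals and every $\omega_e$ is constant on positive arguments. Uncapacitated fixed-charge flow and single-sink buy-at-bulk network design with concave costs are also special cases. We count evaluating, adding, and comparing costs as single steps.

\begin{theorem}\label{thm:main}
Fix an integer $h$. Given an integer $r\geq2$, \textsc{Concave-Cost Flow} with $k$ terminals on an $n$-vertex directed graph whose underlying graph is $K_h$-minor-free can be solved deterministically in time $2^{\Oh(k\log r/r)}\cdot(nD)^{\Oh(r)}$.
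\end{theorem}

\begin{corollary}\label{cor:steiner}
On edge-weighted $K_h$-minor-free graphs, directed or undirected, \textsc{Steiner Tree} with $k$ terminals can be solved in time
\[
2^{\Oh(\sqrt{k\log k\log n})}\cdot n^{\Oh(1)},\qquad\text{and in time}\qquad (1+\varepsilon)^k\cdot n^{\Oh(\varepsilon^{-1}\log\varepsilon^{-1})}\quad\text{for every } 0<\varepsilon\leq\tfrac12 .
\]
If $\log n=o(k)$, it can be solved in time $2^{o(k)}$.
\end{corollary}

For example, at $n=2^{\sqrt k}$ the exponent drops from $k$ to $k^{3/4}\sqrt{\log k}$. Replacing $\log n$ by $\log k$ in the first bound gives exactly the running time of~\cite{KM14,MPP22}. This suggests a simple reading of the contrast between the two problems. A tour can always be cut at terminals, which take $\log k$ bits to name, while a tree may have to be cut at arbitrary vertices, which take $\log n$ bits.

The weak dependence on $n$ is useful when the graph discretizes a continuous problem. Euclidean \textsc{TSP} and rectilinear \textsc{Steiner Tree} in the plane have subexponential exact algorithms~\cite{BBKK18,FKLPS16}. We are not aware of one for Euclidean \textsc{Steiner Tree}, where the classical method~\cite{Mel61} examines $2^{\Oh(k\log k)}$ topologies.

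\begin{theorem}\label{thm:euclid}
A shortest Euclidean Steiner tree of $k$ distinct points in $\{0,\ldots,2^b-1\}^2$ can be computed in time $2^{\Oh(\sqrt{kb\log k}+b)}$ on a real RAM with square roots. The time is $2^{\Oh(\sqrt k\log k)}$ for polynomially bounded coordinates, and it can be made $2^{o(k)}$ whenever $b=o(k)$.
\end{theorem}

Our lower bounds come from one reduction, and none of them assumes ETH.

\begin{theorem}\label{thm:reduction}
Given an $n$-vertex graph $J$ and an integer $2\leq p\leq n$, one can construct in polynomial time an instance of \textsc{Steiner Tree} on an unweighted undirected planar graph, with $\Oh(p^2\log n)$ terminals, that is a yes-instance if and only if $J$ has a clique of size $p$.
\end{theorem}

\begin{corollary}\label{cor:lower}
The following hold for \textsc{Steiner Tree} on unweighted undirected planar graphs.
\begin{enumerate}[(a)]
\item Suppose there is $\gamma>0$ such that for no fixed $p\geq3$ can $p$-\textsc{Clique} be solved in time $\Oh(n^{\gamma p})$. Then every algorithm with running time $\Oh(2^{\varepsilon k}n^a)$, where $0<\varepsilon\leq1\leq a$, has $a=\Omega(1/\varepsilon)$.
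\item Unless $\mathrm{FPT}=\mathrm{W}[1]$, there is no $2^{o(k)}n^{\Oh(1)}$-time algorithm, with $o(\cdot)$ understood effectively.
\item Unless $\mathrm{NP}\subseteq\mathrm{coNP}/\mathrm{poly}$, there is no kernel of size polynomial in $k$.
\end{enumerate}
\end{corollary}

Thus the degree of the polynomial in the second bound of Corollary~\ref{cor:steiner} is conditionally optimal up to the factor $\log\varepsilon^{-1}$. We have not been able to close this gap.

Several ingredients come from earlier work. Restricting a subset dynamic program to an enumerated family of terminal sets is the strategy of~\cite{KM14,MPP22}, and separators that run along parts of an unknown solution appear in~\cite{MP22,MPP22}. Fuchs et al.~\cite{FKMRRW07} cut a Steiner tree at a few guessed vertices into pieces with few terminals. Our main point is that a separator running along such pieces can be reconstructed from their terminals, without naming their branching vertices. Dorn et al.~\cite{DFLRS10} obtain running times of the form $(1+\varepsilon)^kn^{\Oh_\varepsilon(1)}$ by layering and mention planar \textsc{Steiner Tree} as an application; layering, however, requires $k$ to bound the size of the solution. Theorem~\ref{thm:reduction} uses the idea of~\cite{MPP18} of storing a number in the position of a long path and reading its bits with side branches. Our contribution there is a short construction with explicit bounds.

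Section~\ref{sec:overview} is an informal description of the algorithm. Section~\ref{sec:prelims} collects the tools we use, and Section~\ref{sec:paths} proves a separator lemma. Theorem~\ref{thm:main} and its consequences are proved in Section~\ref{sec:algo}, and the lower bounds in Section~\ref{sec:lower}.

\section{An overview of the algorithm}\label{sec:overview}

We first explain what the dynamic program needs, then how to supply it in an easy case, and finally what changes in general. Nothing in this section is used in the proofs.

\subsection{Restricted dynamic programming}

An optimum flow is supported on a forest $F$. Suppose we split $F$ into two parts that share few vertices. Each part is again a flow. It meets the original demands of a set $S$ of terminals, and it has some additional surplus or deficit at the shared vertices. By concavity, each part is an optimum flow for its own demands. We therefore use states $(S,\beta)$, where $\beta$ is a vector with $\Oh(r)$ nonzero entries, and we combine states by adding flows. There are only $(nD)^{\Oh(r)}$ vectors $\beta$, so the difficulty lies in finding a short list of sets $S$.

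\subsection{Enumerating candidate states}

\paragraph*{Simplifying assumptions.} Suppose that $G$ is planar and that $F$ is a single tree of maximum degree three. We look for one balanced split of $F$.

\paragraph*{Concept 1: fragments.} Deleting $\Oh(r^2)$ vertices breaks $F$ into $\Oh(r^2)$ \emph{fragments}, each with at most $k/r^2$ terminals and at most two deleted neighbors. A fragment may contain many branching vertices. Still, it is an optimum flow, so we can recompute it from its terminals and the flow at its two neighbors.

\paragraph*{Concept 2: a wall.} Fix a rooted spanning tree $\tau$ of $G$. Let every vertex outside $F$ climb $\tau$ until it meets $F$. This covers $G$ by a forest with $\Oh(r^2)$ trees. Planarity then yields $\Oh(r)$ paths of this forest whose union is a balanced separator. These paths and the $\Oh(r)$ fragments they meet form the \emph{wall}. The rest of $F$ touches the wall in only $\Oh(r)$ vertices.

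\paragraph*{Concept 3: guessing the wall.} The fragments in the wall hold $\Oh(k/r)$ terminals. There are $2^{\Oh(k\log r/r)}$ sets of that size. Given the right set, $\Oh(r)$ vertices, and $\Oh(r)$ flow values, we recompute the fragments and repeat the climbs. We then know the wall exactly, and with it the way it divides the terminals.

\subsection{Issues in the general case}

In a minor-free graph the separator of Concept~2 need not exist, as one sees by adding a universal vertex to a grid. We must first delete a bounded set $A$ of vertices. This can shatter $F$ into about $k$ small trees, and with several sources $F$ may have that many components from the start. Giving each its own tree in the forest would bring back the bound $n^{\Oh(\sqrt k)}$.

Instead, each such fragment continues to climb $\tau$ from its highest vertex. One path of the wall may now pass through many fragments, and we cut the forest so that they hold $\Oh(k/r^2)$ terminals together. The many points where the path enters and leaves fragments need not be guessed, because they follow from the climbing rule.

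The structure theorem for minor-free graphs is used only to show that a wall exists. The algorithm computes neither an embedding nor a decomposition.

\section{Preliminaries}\label{sec:prelims}

Logarithms are binary. Constants hidden in $\Oh(\cdot)$ may depend on $h$. The input graph has no loops or parallel arcs, although opposite arcs are allowed. Connectivity, forests, neighbors, and minors refer to the underlying undirected multigraph. For a vector $y$, we write $y|_X$ for the vector that agrees with $y$ on $X$ and is zero elsewhere, and $y(X)$ for the sum of its entries on $X$. The unit vector at $v$ is $\one_v$. In a rooted forest, the \emph{root path} of a vertex is the path from it to the root of its tree.

\paragraph{Optimum flows.} A \emph{flow} is any function $g\colon E(G)\to\mathbb Z_{\geq0}$, and $\dem(g)$ is its vector of inflows minus outflows. Number the arcs $e_1,e_2,\ldots$ and define the \emph{key}
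\[
\kappa(g)=\Big(\sum_e\omega_e(g(e)),\ g(e_1),\ g(e_2),\ \ldots\Big).
\]
Keys are compared lexicographically, and distinct flows have distinct keys. The costs are subadditive, so $\kappa(g+g')\leq\kappa(g)+\kappa(g')$, with equality when the supports are disjoint.

Canceling a directed cycle decreases the key, and only finitely many acyclic flows have a given demand vector $y$. Hence, if some flow has demand $y$, there is a unique one of smallest key. We denote it by $\opt(y)$.

\begin{lemma}\label{lem:opt}
Let $g=\opt(y)$. The support of $g$ is a forest. For every arc set $W$ we have $g|_W=\opt(\dem(g|_W))$, and all entries of $\dem(g|_W)$ have absolute value at most $\|y\|_1/2$.
\end{lemma}
\begin{proof}
Suppose the support contains a cycle, with signed incidence vector $\chi$. Then $g+\chi$ and $g-\chi$ are flows with demand $y$, and concavity gives $\kappa(g+\chi)+\kappa(g-\chi)\leq2\kappa(g)$. This contradicts the choice of $g$.

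If $g'$ had the same demand as $g|_W$ and a smaller key, then $g-g|_W+g'$ would have demand $y$ and key at most $\kappa(g-g|_W)+\kappa(g')<\kappa(g)$. Finally, $g$ is a sum of $\|y\|_1/2$ unit flows on simple paths, which bounds the inflow and the outflow at each vertex.
\end{proof}

The next lemma is the send-and-split method of Erickson, Monma, and Veinott. We include the argument because we need it to respect our tie-breaking.

\begin{lemma}[\cite{EMV87}]\label{lem:emv}
If $y$ has $j$ nonzero entries, then in time $3^jn^{\Oh(1)}$ one can compute $\opt(y)$ or find that it does not exist.
\end{lemma}
\begin{proof}
We may assume that $y\neq0$ and that its entries sum to zero. An optimum flow with two nonzero demands $\pm\sigma$ runs along one path. It is found by a shortest path computation with arc lengths $\kappa(\sigma\one_e)$.

For a nonempty subset $X$ of the support of $y$ and a vertex $v$, let $y_{X,v}=y|_X-y(X)\one_v$. The case $|X|=1$ has just been handled. For $|X|\geq2$ we claim that, if $\opt(y_{X,v})$ exists, then
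\[
\opt(y_{X,v})=\opt\big(y(X)(\one_u-\one_v)\big)+\opt(y_{X_1,u})+\opt(y_{X_2,u})
\]
for some vertex $u$ and some partition of $X$ into nonempty sets $X_1,X_2$. Every sum of this form has demand $y_{X,v}$, so the lemma follows by dynamic programming.

View the support of $\opt(y_{X,v})$ as a spanning forest of $G$. If $X$ meets two of its trees, let $u=v$ and let $X_1$ be the nonempty part of $X$ in a tree that avoids $v$. Then $y(X_1)=0$, and we split the flow into this tree and the rest. Otherwise $X$ lies in one tree. Root it at $v$ if it contains $v$, and arbitrarily if not. Let $u$ be the lowest common ancestor of $X$, and let $X_1$ be the nonempty part of $X$ in one branch below $u$. Split the flow into this branch, the other branches below $u$, and the rest. In both cases the parts have the stated demands, and they are optimum by Lemma~\ref{lem:opt}.
\end{proof}

\paragraph{Minor-free graphs.} The \emph{adhesion sets} of a tree decomposition are the intersections of adjacent bags. The \emph{torso} of a bag is the subgraph it induces, with each of its adhesion sets turned into a clique.

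Call a graph \emph{$p$-nearly embedded} if it can be written as $G_0\cup G_1\cup\dots\cup G_j$ with $j\leq p$, as follows. The graph $G_0$ is drawn on a surface of Euler genus at most $p$. The graphs $G_1,\ldots,G_j$, called \emph{vortices}, are pairwise disjoint and are assigned pairwise disjoint closed discs in the surface. The disc of $G_i$ meets the drawing of $G_0$ exactly in the vertices $x_1,\ldots,x_t$ common to $G_0$ and $G_i$. These \emph{rim vertices} lie on its boundary in this order, and $G_i$ has a path decomposition $(X_1,\ldots,X_t)$ with $x_a\in X_a$ and $|X_a|\leq p$ for all $a$.

\begin{theorem}[\cite{RS03}]\label{thm:structure}
For every $h$ there is $p$ such that every $K_h$-minor-free graph has a tree decomposition with adhesion sets of size at most $p$, in which every torso becomes $p$-nearly embedded after deleting at most $p$ vertices.
\end{theorem}

\begin{theorem}[\cite{DFHT05}]\label{thm:dom}
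Graphs of bounded Euler genus that have a dominating set of size $m$ have treewidth $\Oh(\sqrt m)$.
\end{theorem}

\section{Root paths}\label{sec:paths}

This section provides the separators from which walls are built. Separators and decompositions made of root paths are well known~\cite{Epp00,AG06,DMW17}, and we treat vortices as in~\cite{DMW17}. We need a version for an arbitrary forest that is chosen after the exceptional vertices have been deleted.

\begin{lemma}\label{lem:sep}
Let $G$ be $K_h$-minor-free and let $S\subseteq V(G)$. There is a set $A$ of $\Oh(1)$ vertices with the following property. For every component $K$ of $G-A$ and every rooted spanning forest $\Phi$ of $K$ with $m$ trees, there are $\Oh(\sqrt m)$ root paths of $\Phi$ whose deletion leaves at most $|S|/2$ vertices of $S$ in each remaining component of $K$.
\end{lemma}

We first consider nearly embedded graphs.

\begin{lemma}\label{lem:td}
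Fix $p$. Let $H$ be a subgraph of a $p$-nearly embedded graph, and let $\Phi$ be a rooted spanning forest of $H$ with $m\geq1$ trees. Then $H$ has a tree decomposition in which every bag is covered by $\Oh(\sqrt m)$ root paths of $\Phi$.
\end{lemma}
\begin{proof}
Suppose first that there are no vortices. Attach a short pendant stub to each vertex, and thicken the trees of $\Phi$ to pairwise disjoint thin discs. Place a \emph{node} wherever a stub or an end of an edge outside $\Phi$ leaves a disc, and label the node with the vertex it comes from. For every vertex $v$, the nodes labeled by descendants of $v$, including $v$, are consecutive around their disc. Indeed, if $v$ is not a root, then cutting the disc across the edge from $v$ to its parent separates these nodes from the others.

Define a graph $\Gamma$ on the nodes. Join consecutive nodes around each disc, and join the two nodes of each edge outside $\Phi$. Inside each disc add a hub adjacent to all its nodes. Then $\Gamma$ is drawn on the same surface and is dominated by the $m$ hubs. By Theorem~\ref{thm:dom} it has a tree decomposition of width $\Oh(\sqrt m)$.

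Remove the hubs from the bags and replace every node by the root path of its label. A vertex $v$ now lies exactly in the bags that held a node labeled by a descendant of $v$. These nodes form a nonempty connected set in $\Gamma$, so the bags form a subtree. Every edge of $\Phi$ lies on a root path, and every other edge has two adjacent nodes. Thus we have the required decomposition of $H$.

In the general case, let $H^+$ consist of $H\cap G_0$ and all rim vertices. Inside the disc of each vortex, add the path $x_1\ldots x_t$ and a new vertex adjacent to all of $x_1,\ldots,x_t$. Make this new vertex a root, and make it the parent of $x_1,\ldots,x_t$. Every other vertex of $H^+$ has all its edges in $G_0$, and it keeps its parent from $\Phi$ if it has one. This gives a spanning forest of $H^+$ with at most $m+p$ trees. Each of its root paths consists of a part of a root path of $\Phi$, at most one rim vertex, and at most one new vertex.

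Apply the first part to $H^+$. Each bag has $\Oh(\sqrt m)$ rim vertices. For each such vertex $x_a$, add the set $X_a$ of its vortex to the bag. A vortex vertex $v$ now lies exactly in the bags that originally met $\{x_a: v\in X_a\}$. This set spans a path in $H^+$, so the bags form a subtree. All vortex edges are covered as well. Restricting the bags to $V(H)$ gives a tree decomposition of $H$. Each bag gained $\Oh(\sqrt m)$ vertices, and we cover these by their own root paths.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
Take the decomposition of Theorem~\ref{thm:structure}. Like every tree decomposition, it has a bag $M$ such that each component of $G-M$ contains at most $|S|/2$ vertices of $S$. Let $A$ be the set whose deletion makes the torso of $M$ nearly embedded. The neighborhood of each component of $G-M$ lies in an adhesion set, so it is a clique of size at most $p$ in the torso.

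Given $K$ and $\Phi$, let $H$ be the subgraph of the torso induced by $M\cap V(K)$. If $H$ is empty, no paths are needed. Otherwise, define a rooted spanning forest $\Phi'$ of $H$: the parent of a vertex is its nearest proper $\Phi$-ancestor in $M$. A tree of $\Phi$ rooted in $M$ gives one tree of $\Phi'$. A tree rooted in a component of $G-M$ gives at most $p$ trees, since their roots are neighbors of that component. So $\Phi'$ has at most $pm$ trees, and each of its root paths is covered by one of $\Phi$. Take the tree decomposition of $H$ given by Lemma~\ref{lem:td}.

Assign each vertex of $H$ to a bag containing it. Assign all vertices of each component of $K-M$ to one bag containing the neighborhood of this component in $K$, which is a clique of $H$. Choose a bag $X$ such that each subtree left by removing $X$ from the decomposition is assigned at most $|S|/2$ vertices of $S$.

Consider a component $K'$ of $K-X$. If it avoids $M$, it has at most $|S|/2$ vertices of $S$ by the choice of $M$. Otherwise its vertices in $M$ are connected in $H-X$, so they occur in only one of the subtrees. Every component of $K-M$ inside $K'$ has a neighbor among them, and so it is assigned to the same subtree. Again $K'$ has at most $|S|/2$ vertices of $S$. The root paths covering $X$ are therefore as required.
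\end{proof}

\section{The algorithm}\label{sec:algo}

We now prove Theorem~\ref{thm:main}. Let $T$ be the set of terminals and put $N=nD$. The algorithm can only output a flow with demand $d$, so we may assume that one exists, and also that $T\neq\emptyset$. Let $f=\opt(d)$. Let $F$ be the forest formed by the arcs with positive flow and their endpoints; note that $T\subseteq V(F)$. Root each tree of $F$ arbitrarily, ignoring directions. Each arc of $F$ is \emph{owned} by its endpoint farther from the root.

\begin{definition}
For $Z\subseteq V(G)$, let $f_Z$ be the restriction of $f$ to the arcs owned by vertices of $Z$, and let $\beta_Z=\dem(f_Z)-d|_Z$. The \emph{boundary} $\partial Z$ is the set of vertices $v$ that have a child $w$ in $F$ such that exactly one of $v,w$ belongs to $Z$.
\end{definition}

If $v\notin\partial Z$, then $f_Z$ keeps all arcs of $F$ at $v$ when $v\in Z$, and none of them when $v\notin Z$. Hence $\beta_Z$ is supported on $\partial Z$. By Lemma~\ref{lem:opt}, its entries have absolute value at most $D$, and
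\begin{equation}\label{eq:fz}
f_Z=\opt(d|_{Z\cap T}+\beta_Z).
\end{equation}
Both $f_Z$ and $\beta_Z$ are additive over partitions of $Z$.

The main step is the following lemma. Its algorithm knows neither $F$ nor $Z$.

\begin{lemma}\label{lem:enum}
There is an integer $C=C(h)\geq1$ with the following property. Given $S\subseteq T$ and an integer $q\geq2$, one can compute in time $q^{\Oh(|S|/q)}N^{\Oh(q)}$ a list $\Ll(S,q)$ of partitions $(S_1,S_2)$ of $S$ such that:
\begin{enumerate}[(a)]
\item every listed partition has $|S_1|,|S_2|\leq\max(1,2|S|/3)$;
\item every $Z\subseteq V(G)$ with $Z\cap T=S$ and $|\partial Z|\leq q^2$ has a partition $(Z_1,Z_2)$ such that $(Z_1\cap T,Z_2\cap T)$ is listed and $|\partial Z_1|,|\partial Z_2|\leq|\partial Z|+Cq$.
\end{enumerate}
\end{lemma}

We prove it in Sections~\ref{sec:wall} and~\ref{sec:enum}. Section~\ref{sec:dp} then gives the dynamic program.

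\subsection{Constructing a wall}\label{sec:wall}

Let $s=|S|$. If $s\leq1$, the list containing only $(S,\emptyset)$ satisfies Lemma~\ref{lem:enum}, so assume $s\geq2$. Fix $Z$ as in part~(b), and let $A$ be the set given by Lemma~\ref{lem:sep} for $S$. Let $\tau$ be a rooted spanning forest of $G-A$ with one tree per component, computed from $A$ by a fixed deterministic rule. Let $Y$ be the subforest of $F$ induced by $(Z\cap V(F))\cup\partial Z$. Note that $S\subseteq V(Y)$.

\begin{claim}\label{cl:fragments}
There is a set $B$ of $\Oh(q^2)$ vertices with $\partial Z\cup(A\cap V(Y))\subseteq B\subseteq V(Y)$ such that every component of $Y-B$ is contained in $Z$, has at most $s/q^2$ terminals, and has at most two neighbors in $F$, all of them in $B$.
\end{claim}
\begin{proof}
Root the trees of $Y$. Repeatedly select a deepest vertex whose remaining subtree contains more than $s/q^2$ vertices of $S$, and discard that subtree. Fewer than $q^2$ vertices are selected. Add $\partial Z$ and $A\cap V(Y)$, and close the set under lowest common ancestors within each tree. The closure at most doubles the size. Call the result $B$.

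A component of $Y-B$ has at most $s/q^2$ vertices of $S$. In $Y$ it has at most one neighbor above it and, by the closure, at most one below it. Its vertices lie in $Z\setminus\partial Z$, so all its terminals belong to $S$. Moreover, in $F$ the children of such a vertex lie in $Z$, and its parent lies in $Z\cup\partial Z$. Hence the component has the same neighbors in $F$ as in $Y$.
\end{proof}

The components of $Y-B$ are the \emph{fragments}. They are connected in $G-A$. A fragment is \emph{anchored} if it has an $F$-neighbor in $B\setminus A$, and we then fix one such neighbor as its \emph{anchor}. Otherwise it is \emph{floating}. The \emph{top} of a floating fragment is its vertex of smallest depth in $\tau$, with ties broken by a fixed order on $V(G)$.

\paragraph{The forest $\Phi$.} Suppose that some component $K$ of $G-A$ contains more than $s/2$ vertices of $S$. We define parents for the vertices of $K$.
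\begin{itemize}
\item The vertices of $B$ have no parent.
\item In an anchored fragment, parents lead along $F$ to the anchor.
\item In a floating fragment, parents lead along $F$ to the top.
\item Tops and vertices outside $Y$ keep their parent from $\tau$, if they have one.
\end{itemize}
These rules create no cycle. To see this, give each vertex outside $Y$ its depth in $\tau$, and give each floating fragment the depth of its top. A step of the last kind either decreases this depth or enters $B$ or an anchored fragment, and in the latter cases the walk ends in $B$. We have thus obtained a rooted spanning forest of $K$ with at most $|B|+1$ trees.

Give each top a weight equal to the number of terminals in its fragment. As long as some nonroot top has total weight more than $s/q^2$ in its subtree, choose a deepest such top and make it a root. A tree detached in this way is never cut again, so there are fewer than $q^2$ cuts. Let $\Phi$ be the resulting forest. It has $\Oh(q^2)$ trees.

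\begin{claim}\label{cl:path}
A root path of $\Phi$ contains at most one vertex of $B$ and meets at most one anchored fragment. The fragments it meets contain at most $3s/q^2$ terminals in total.
\end{claim}
\begin{proof}
The vertices of $B$ are roots, and a path entering an anchored fragment ends at its anchor. This proves the first statement. A path that meets a floating fragment contains its top. The nonroot tops on the path lie in the subtree of the highest one, so their total weight is at most $s/q^2$. A top that is the root and an anchored fragment each add at most $s/q^2$.
\end{proof}

\paragraph{The wall.} Lemma~\ref{lem:sep} gives $\Oh(q)$ root paths of $\Phi$, which we call the \emph{chosen paths}. If there is no component $K$ as above, we choose no paths. Let $P$ be the set of vertices on the chosen paths, and let $R$ be the union of the vertex sets of the fragments that meet $P$. Let $N_F(R)$ denote the set of $F$-neighbors of $R$ outside $R$. Define the \emph{interface} $I$ and the \emph{wall} $U$ by
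\[
I=A\cup(B\cap P)\cup N_F(R),\qquad U=P\cup R\cup I .
\]
Floating fragments have all their $F$-neighbors in $A$. Claims~\ref{cl:fragments} and~\ref{cl:path} therefore give
\begin{equation}\label{eq:sizes}
|I|=\Oh(q)\qquad\text{and}\qquad|R\cap T|=\Oh(s/q).
\end{equation}
Directly from the definitions we also have
\begin{equation}\label{eq:incl}
R\cap I=\emptyset,\qquad U\cap V(Y)\subseteq R\cup I,\qquad (R\cup I)\setminus A\subseteq V(Y).
\end{equation}

Partition $V(G)$ into the following \emph{classes}: the components of $G-U$, the fragments inside $R$, the single vertices of $I$, and the set $U\setminus(R\cup I)$. The last class avoids $Y$, and hence $S$. Every other class contains at most $s/2$ vertices of $S$, by the choice of the paths and because $s,q\geq2$.

We can therefore form a union $Z'$ of classes with $s/3\leq|Z'\cap S|\leq2s/3$. Take a single class with at least $s/3$ vertices of $S$ if there is one, and otherwise add classes until $s/3$ is reached. We do this by a fixed rule that depends only on $S$ and the partition into classes. Put $Z_1=Z\cap Z'$ and $Z_2=Z\setminus Z'$.

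\begin{claim}\label{cl:boundary}
For $i=1,2$ we have $|\partial Z_i|\leq|\partial Z|+2|I|$.
\end{claim}
\begin{proof}
Let $v\in\partial Z_i\setminus\partial Z$, and let $w$ be a child of $v$ in $F$ such that exactly one of $v,w$ lies in $Z_i$. Since $v\notin\partial Z$, both lie in $Z$. Thus they belong to $Y$ and are in different classes.

Suppose that neither is in $I$. If one is in $R$, then the other is in the same fragment, because $N_F(R)\subseteq I$. If neither is in $R$, then by~\eqref{eq:incl} both avoid $U$, so they are in the same component of $G-U$. Both cases are impossible. Hence $v$ belongs to $I$ or is the parent in $F$ of a vertex of $I$.
\end{proof}

\subsection{Enumerating walls}\label{sec:enum}

It remains to show that the partition into classes has a short description. Let $W$ be the set of arcs of $F$ with an endpoint in $R$. Then
\[
\dem(f|_W)=d|_{R\cap T}+\beta
\]
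for a vector $\beta$ that is supported on $I$ and has entries of absolute value at most $D$. The \emph{description} of the wall consists of $A$, $I$, $\beta$, the set $R\cap T$, and the first and last vertices of the chosen paths.

\begin{claim}\label{cl:reconstruct}
From the description one can compute the partition into classes in time $2^{\Oh(s/q+q)}n^{\Oh(1)}$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:opt}, we have $f|_W=\opt(d|_{R\cap T}+\beta)$. By~\eqref{eq:sizes} and Lemma~\ref{lem:emv}, we can compute this flow, and hence its support $W$, in the stated time. Since $F$ has no isolated vertices, $R$ is the set of endpoints of arcs of $W$ that are not in $I$. The fragments inside $R$ are the components that $W$ induces on $R$. Such a fragment is floating exactly when all its neighbors through $W$ lie in $A$. From $A$ we compute $\tau$ and the tops of these floating fragments. One of these tops is a root of $\Phi$ exactly when it is the last vertex of a chosen path.

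It remains to find $P\setminus V(Y)$. Outside $Y$ the forests $\Phi$ and $\tau$ have the same parents. So this set is a union of upward paths in $\tau$. Each starts either at the first vertex of a chosen path or at the $\tau$-parent of a nonroot top in $R$. Conversely, all these starting points belong to $P$.

From each starting point we climb $\tau$, and we stop on reaching $R\cup I$ or the root of the tree; the climb may stop at once. The climb follows a chosen path until it first meets $Y$. By~\eqref{eq:incl}, that vertex is in $R\cup I$, and no earlier vertex of the climb is. Hence the visited vertices outside $R\cup I$ are exactly those of $P\setminus V(Y)$. We now know $U$ and all the classes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:enum}]
A description consists of $\Oh(q)$ vertices, $\Oh(q)$ integers of absolute value at most $D$, and a subset of $S$ of size $\Oh(s/q)$. Using $\sum_{i\leq j}\binom si\leq(es/j)^j$ for $1\leq j\leq s$, we see that there are $q^{\Oh(s/q)}N^{\Oh(q)}$ candidates.

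For each candidate, run the procedure of Claim~\ref{cl:reconstruct}, form $Z'$ by the fixed rule, and list $(S\cap Z',S\setminus Z')$. Discard the candidate if a step fails or if the result violates~(a). For every $Z$ as in~(b), the true description of its wall is among the candidates. Part~(b) then follows from Claim~\ref{cl:boundary} and~\eqref{eq:sizes}.
\end{proof}

\subsection{Dynamic programming algorithm}\label{sec:dp}

We apply Lemma~\ref{lem:enum} over several levels with geometrically decreasing $q$. Put
\[
\lambda=11C,\qquad m=\lceil\log_{3/2}r\rceil,\qquad q_i=\big\lceil\lambda r(2/3)^{i/2}\big\rceil\quad\text{for }0\leq i<m .
\]
For $i<m$ we have $(2/3)^i>1/r$, so $q_i^2\geq\lambda^2r$. Also $q_i\leq2\lambda r(2/3)^{i/2}$, so the numbers $q_i$ sum to at most $11\lambda r$. Consequently
\begin{equation}\label{eq:budget}
C\sum_{j<m}q_j\ \leq\ \lambda^2r\ \leq\ q_i^2\qquad\text{for all }i<m .
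\end{equation}

Let $\Ff_0=\{T\}$. For $i<m$, let $\Ff_{i+1}$ consist of both sides of all partitions in $\Ll(S,q_i)$, over all $S\in\Ff_i$. The members of $\Ff_i$ have size at most $\max(1,(2/3)^ik)$. For those of size at least two, $|S|/q_i\leq(k/r)(2/3)^{i/2}$. Since $\log q_i=\Oh(\log r)$, multiplying the bounds of Lemma~\ref{lem:enum} over the levels gives two geometric series in the exponent. All the families and lists can thus be computed in time $2^{\Oh(k\log r/r)}N^{\Oh(r)}$.

Let $\Bb$ be the set of integer vectors on $V(G)$ with at most $\lambda^2r$ nonzero entries, each of absolute value at most $D$. Then $|\Bb|=N^{\Oh(r)}$. For $i=m,\ldots,0$, every $S\in\Ff_i$, and every $\beta\in\Bb$, we compute an entry $g_i[S,\beta]$. It is either undefined or a flow with demand $d|_S+\beta$.
\begin{itemize}
\item For $i=m$, the entry is $\opt(d|_S+\beta)$, if this exists. As $|S|\leq\max(1,k/r)$, Lemma~\ref{lem:emv} finds it in time $2^{\Oh(k/r+r)}n^{\Oh(1)}$.
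\item For $i<m$, the entry is the flow of smallest key among the defined sums $g_{i+1}[S_1,\beta_1]+g_{i+1}[S_2,\beta_2]$, where $(S_1,S_2)\in\Ll(S,q_i)$ and $\beta_1,\beta_2\in\Bb$ satisfy $\beta_1+\beta_2=\beta$.
\end{itemize}
Filling the table takes time $2^{\Oh(k\log r/r)}N^{\Oh(r)}$.

\begin{lemma}\label{lem:dp}
If $Z\cap T\in\Ff_i$ and $|\partial Z|\leq C\sum_{j<i}q_j$, then $g_i[Z\cap T,\beta_Z]=f_Z$.
\end{lemma}
\begin{proof}
By~\eqref{eq:budget}, we have $\beta_Z\in\Bb$. We use downward induction on $i$. For $i=m$ the statement is~\eqref{eq:fz}. For $i<m$, inequality~\eqref{eq:budget} gives $|\partial Z|\leq q_i^2$. So Lemma~\ref{lem:enum} provides a partition $(Z_1,Z_2)$ of $Z$ whose parts satisfy the hypothesis for $i+1$. By induction, $f_{Z_1}+f_{Z_2}=f_Z$ is one of the sums considered for the entry. By~\eqref{eq:fz}, it has the smallest key among them.
\end{proof}

\subsection{Wrap up}

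Apply Lemma~\ref{lem:dp} with $i=0$ and $Z=V(G)$, whose boundary is empty. It gives $g_0[T,0]=f$, which proves Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:steiner}]
Replace each undirected edge by two opposite arcs, and model the problem as in the introduction, so that $D\leq2n$. The three bounds follow by taking for $r$ an integer at least $2$ of order, respectively, $\sqrt{k\log k/\log n}$, a large constant times $\varepsilon^{-1}\log\varepsilon^{-1}$, and $\sqrt{k/\log n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
A shortest Steiner tree consists of straight segments, and at each of its nonterminal vertices exactly three segments meet at angles of $120^\circ$~\cite{GP68}. We list $2^{\Oh(b)}$ points that include all these vertices, using an algebraic form of Melzak's construction~\cite{Mel61}.

Identify the plane with $\mathbb C$ and let $\zeta=e^{\pi i/3}$. Consider a segment of the tree that leaves a nonterminal vertex $x$ in the direction of a unit vector $u$. Its \emph{branch} is the part of the tree reached through it without passing through a terminal. We claim that some point $x+tu$ with $t>0$ equals $\sum_z\eta_zz$, where $z$ ranges over the terminals of the branch and each $\eta_z$ is a power of $\zeta$.

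If the segment ends at a terminal, take that terminal. Otherwise it ends at a vertex $x'$, from which two smaller branches leave in the directions $u\zeta$ and $u\bar\zeta$. By induction they give points $y_1=x'+t_1u\zeta$ and $y_2=x'+t_2u\bar\zeta$. Since $\zeta+\bar\zeta=1$, the point
\[
\bar\zeta y_1+\zeta y_2=x'+(t_1+t_2)u
\]
proves the claim.

Every power of $\zeta$ has the form $a+a'\zeta$ with $a,a'\in\{-1,0,1\}$. So each point given by the claim has the form $\alpha+\alpha'\zeta$, where $\alpha,\alpha'$ are Gaussian integers with coordinates of absolute value at most $k2^b$. As $k\leq4^b$, there are $2^{\Oh(b)}$ such points. The three branches at $x$ give three of them, $y_j=x+t_ju\zeta^{2j}$ for $j=0,1,2$. These determine $x$: the sum $\sum_j\zeta^{-2j}y_j=(t_0+t_1+t_2)u$ determines $u$, and $x$ is then the intersection of two known lines. Trying all triples gives the list.

Add the terminals to the list, draw the segments between all pairs of listed points, and subdivide them at intersections. This gives a planar graph with $2^{\Oh(b)}$ vertices, weighted by Euclidean length, that contains a shortest Steiner tree. Our algorithm only adds and compares weights, so Corollary~\ref{cor:steiner} applies and gives the stated bounds.
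\end{proof}

\section{The lower bound}\label{sec:lower}

We prove Theorem~\ref{thm:reduction}. We may assume that $J$ has an edge. Identify its vertices with distinct strings of $\ell=\lceil\log n\rceil$ bits. We build a planar instance with polynomially bounded positive integer weights. Replacing each edge of weight $w$ by a path of $w$ edges then makes it unweighted.

\subsection{Constructing the instance}

The graph has $p$ horizontal \emph{rows}, each made of $p$ \emph{blocks}. The \emph{tracks} of block $j$ of row $i$, or block $(i,j)$ for short, are the pairs $(v,u)\in V(J)^2$ with $v=u$ if $i=j$, and with $vu\in E(J)$ if $i\neq j$. We draw them as horizontal lines in lexicographic order. A cheap tree will follow one track in each block. The value $v$ will be constant along each row, and $u$ will be the same in vertically adjacent blocks.

\paragraph{Tests.} A \emph{test} in a block points up or down and has a function $\varphi$ from the tracks to $\{0,1\}$. The \emph{rank} of a track in the test is its number $1,2,\ldots$, counted from the top for an upward test and from the bottom for a downward test.

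The test consists of two vertical paths of unit-weight edges, called \emph{columns}: column $0$ on the left and column $1$ on the right. Column $c$ starts at a \emph{port} $a_c$, which lies above the row for an upward test and below it for a downward test. A track of rank $y$ meets column $c$ in the vertex at distance $3y$ from $a_c$ if its $\varphi$-value is $c$, and at distance $3y+1$ otherwise. The column ends at the last track.

If $i>1$, block $(i,j)$ has $\ell$ upward tests, and in the $t$-th one $\varphi(v,u)$ is the negation of the $t$-th bit of $u$. If $i<p$, it has $\ell$ downward tests, and in the $t$-th one $\varphi(v,u)$ is the $t$-th bit of $u$. The tests are placed from left to right in this order.

\paragraph{Rows.} Between consecutive blocks of a row we put a \emph{junction}, which is an independent set with one vertex for each $v\in V(J)$, in lexicographic order. A track $(v,u)$ of either adjacent block meets the junction in the vertex for $v$. All tracks of the first blocks start in one terminal $\rho$, common to all rows. All tracks of the last block of row $i$ end in a terminal $z_i$.

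A row is thus a sequence of \emph{layers}: first $\rho$, then columns and junctions, and finally $z_i$. A \emph{gap} is a pair of consecutive layers of a row, and it belongs to one block. In each gap, every track of that block has a \emph{horizontal edge} joining its vertices in the two layers.

Let $g$ be the total number of gaps, and put $\Lambda=2n^2(g+1)+1$. A horizontal edge touches one or two tests. Its weight is $\Lambda$ minus the sum of the ranks of its track in these tests, so it is at least $\Lambda-2n^2$.

\paragraph{Links.} Let $a_0,a_1$ be the ports of the $t$-th downward test of block $(i,j)$, and let $a_0',a_1'$ be the ports of the $t$-th upward test of block $(i+1,j)$. For each of the four pairs
\[
\{a_0,a_1\},\qquad\{a_0',a_1'\},\qquad\{a_0,a_0'\},\qquad\{a_1,a_1'\}
\]
add a \emph{link terminal}, joined to both ports of the pair by edges of weight $M=\Lambda g+1$. These edges form a cycle in the strip between the two rows. The matched tests occur in the same order on both sides of the strip, so the whole graph is planar.

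There are $L=4p(p-1)\ell$ link terminals, and so $L+p+1=\Oh(p^2\log n)$ terminals in total. The budget is $LM+\Lambda g$.

\subsection{Correctness}

Suppose that $v_1,\ldots,v_p$ form a clique. In block $(i,j)$ take the horizontal edges of the track $(v_i,v_j)$. In each test, join this track to the port indexed by its $\varphi$-value. If the track has rank $y$, this costs $3y$, which equals the discount that the test gives on its three horizontal edges. Two matched tests use ports with different indices, so each link terminal can be attached by one edge. The resulting tree has weight exactly $LM+\Lambda g$.

Conversely, consider a Steiner tree within the budget. It has at most $L$ edges of weight $M$, so every link terminal is a leaf. Delete these leaves. What remains is a tree of weight at most $\Lambda g$ that contains $\rho$, every $z_i$, and a port from every linked pair. In particular, it contains a port of every test.

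The rows meet only in $\rho$, so the tree has a horizontal edge in every gap. Since $(g+1)(\Lambda-2n^2)>\Lambda g$, it has exactly one in each. Therefore two consecutive horizontal edges are connected inside the layer between them. A port in the tree is likewise connected to them inside its column.

Consider a test. Let $y,y',y''$ be the ranks of the horizontal edges used before, between, and after its columns. Define its \emph{excess} as the number of tree edges in its columns minus $(y+y'+y'')$. The weight of the tree is $\Lambda g$ plus the sum of all excesses.

\begin{claim}
Every excess is nonnegative. If it is zero, then $y=y'=y''$, and the tree contains exactly one port of the test, namely the one indexed by the $\varphi$-value of this track.
\end{claim}
\begin{proof}
By symmetry, assume that the tree contains $a_0$. It then has at least $3\max(y,y')$ edges in column $0$ and at least $2|y'-y''|$ edges in column $1$. The excess is at least
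\[
\big(3\max(y,y')-y-2y'\big)+\big(2|y'-y''|+y'-y''\big)\ \geq\ |y-y'|+|y'-y''| .
\]
If the excess is zero, then the ranks are equal and the columns hold exactly $3y$ tree edges. Reaching the port indexed by the $\varphi$-value takes $3y$ edges, and reaching the other takes $3y+1$.
\end{proof}

It follows that all excesses are zero, so the tree follows a single track $(v_{ij},u_{ij})$ in each block $(i,j)$. A junction has no edges inside it, so $v_{ij}$ does not depend on $j$; call it $v_i$. The pairs $\{a_0,a_0'\}$ and $\{a_1,a_1'\}$ force matched tests to use ports with different indices. Hence $u_{ij}$ and $u_{i+1,j}$ agree in every bit, and $u_{ij}$ does not depend on $i$. Block $(j,j)$ shows that this common value is $v_j$. For $i\neq j$, block $(i,j)$ then shows that $v_iv_j\in E(J)$. Thus $J$ has a clique of size $p$, and Theorem~\ref{thm:reduction} is proved.

\begin{proof}[Proof of Corollary~\ref{cor:lower}]
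For (a), let $p=\max(3,\lceil\sqrt{a/\varepsilon}\rceil)$. The reduction followed by the assumed algorithm solves $p$-\textsc{Clique} in time $n^{\Oh(\varepsilon p^2+a)}=n^{\Oh(a)}$, with absolute constants in the exponent. Hence $\gamma\sqrt{a/\varepsilon}=\Oh(a)$, that is, $a=\Omega(\gamma^2/\varepsilon)$.

For (b), such an algorithm would solve $p$-\textsc{Clique} in time $2^{o(p^2\log n)}n^{\Oh(1)}$. The first factor is at most $n$ once $n$ exceeds a computable function of $p$. So \textsc{Clique} would be fixed-parameter tractable.

For (c), take $t$ instances of \textsc{Clique} with the same $n$ and $p$, and apply the reduction to their disjoint union. The result is a yes-instance exactly when one of them is, and it has $\Oh(p^2\log(tn))$ terminals. This is an OR-cross-composition from an NP-hard problem, which excludes a polynomial kernel unless $\mathrm{NP}\subseteq\mathrm{coNP}/\mathrm{poly}$~\cite{BJK14}.
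\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AG06} I.~Abraham and C.~Gavoille. Object location using path separators. In \emph{PODC}, 2006.

\bibitem{BBKK18} M.~de Berg, H.~L. Bodlaender, S.~Kisfaludi-Bak, and S.~Kolay. An ETH-tight exact algorithm for Euclidean TSP. In \emph{FOCS}, 2018.

\bibitem{BHKK07} A.~Bj\"orklund, T.~Husfeldt, P.~Kaski, and M.~Koivisto. Fourier meets M\"obius: fast subset convolution. In \emph{STOC}, 2007.

\bibitem{BJK14} H.~L. Bodlaender, B.~M.~P. Jansen, and S.~Kratsch. Kernelization lower bounds by cross-composition. \emph{SIAM J. Discrete Math.}, 28(1), 2014.

\bibitem{DFHT05} E.~D. Demaine, F.~V. Fomin, M.~Hajiaghayi, and D.~M. Thilikos. Subexponential parameterized algorithms on bounded-genus graphs and $H$-minor-free graphs. \emph{J. ACM}, 52(6), 2005.

\bibitem{DFLRS10} F.~Dorn, F.~V. Fomin, D.~Lokshtanov, V.~Raman, and S.~Saurabh. Beyond bidimensionality: parameterized subexponential algorithms on directed graphs. In \emph{STACS}, 2010. arXiv:1001.0821.

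\bibitem{DW71} S.~E. Dreyfus and R.~A. Wagner. The Steiner problem in graphs. \emph{Networks}, 1(3), 1971.

\bibitem{DMW17} V.~Dujmovi\'c, P.~Morin, and D.~R. Wood. Layered separators in minor-closed graph classes with applications. \emph{J. Combin. Theory Ser. B}, 127, 2017.

\bibitem{ELSX26} Ajaykrishnan E~S, D.~Lokshtanov, S.~Saurabh, and J.~Xue. After ETH: Directed Hamiltonicity in subexponential time. arXiv:2612.06420, 2026.

\bibitem{Epp00} D.~Eppstein. Diameter and treewidth in minor-closed graph families. \emph{Algorithmica}, 27, 2000.

\bibitem{EMV87} R.~E. Erickson, C.~L. Monma, and A.~F. Veinott, Jr. Send-and-split method for minimum-concave-cost network flows. \emph{Math. Oper. Res.}, 12(4), 1987.

\bibitem{FKLPS16} F.~V. Fomin, S.~Kolay, D.~Lokshtanov, F.~Panolan, and S.~Saurabh. Subexponential algorithms for rectilinear Steiner tree and arborescence problems. In \emph{SoCG}, 2016.

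\bibitem{FLMPPS22} F.~V. Fomin, D.~Lokshtanov, D.~Marx, M.~Pilipczuk, M.~Pilipczuk, and S.~Saurabh. Subexponential parameterized algorithms for planar and apex-minor-free graphs via low treewidth pattern covering. \emph{SIAM J. Comput.}, 51(6), 2022.

\bibitem{FKMRRW07} B.~Fuchs, W.~Kern, D.~M\"olle, S.~Richter, P.~Rossmanith, and X.~Wang. Dynamic programming for minimum Steiner trees. \emph{Theory Comput. Syst.}, 41(3), 2007.

\bibitem{GP68} E.~N. Gilbert and H.~O. Pollak. Steiner minimal trees. \emph{SIAM J. Appl. Math.}, 16(1), 1968.

\bibitem{KM14} P.~N. Klein and D.~Marx. A subexponential parameterized algorithm for Subset TSP on planar graphs. In \emph{SODA}, 2014.

\bibitem{LT80} R.~J. Lipton and R.~E. Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.}, 9(3), 1980.

\bibitem{MP22} D.~Marx and M.~Pilipczuk. Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams. \emph{ACM Trans. Algorithms}, 18(2), 2022.

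\bibitem{MPP18} D.~Marx, M.~Pilipczuk, and M.~Pilipczuk. On subexponential parameterized algorithms for Steiner Tree and Directed Subset TSP on planar graphs. In \emph{FOCS}, 2018.

\bibitem{MPP22} D.~Marx, M.~Pilipczuk, and M.~Pilipczuk. A subexponential parameterized algorithm for Directed Subset Traveling Salesman Problem on planar graphs. \emph{SIAM J. Comput.}, 51(2), 2022. arXiv:1707.02190.

\bibitem{MPP26} D.~Marx, M.~Pilipczuk, and M.~Pilipczuk. Pattern-sparse tree decompositions in $H$-minor-free graphs. arXiv:2603.29825, 2026.

\bibitem{Mel61} Z.~A. Melzak. On the problem of Steiner. \emph{Canad. Math. Bull.}, 4(2), 1961.

\bibitem{RS03} N.~Robertson and P.~D. Seymour. Graph minors. XVI. Excluding a non-planar graph. \emph{J. Combin. Theory Ser. B}, 89(1), 2003.

\end{thebibliography}

\end{document}
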